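\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\FF{{\mathbb F}}
\def\DD{{\mathbb D}}
\def\VV{{\mathbb V}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\cF{{\mathcal F}}
\def\cE{{\mathcal E}}
\def\cM{{\mathcal M}}
\def\cT{{\mathcal T}}
\def\fG{{\mathfrak G}}
\def\La{\Lambda}
\def\et{\mathrm{et}}
\DeclareMathOperator{\coh}{H}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\corank}{corank}

\begin{document}
\title{Growth numbers of abelian varieties over function fields}
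\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global function field of characteristic $p$. Let $L/K$ be the pro-$p$ extension cut out by an algebraic Hecke character with $p$-adic exponents. Let $A$ be an abelian variety over $K$, potentially ordinary at the ramified places.

We prove that, unless the character is of anticyclotomic type, the dual Selmer group of $A$ over $L$ is torsion and almost all twisted central values of $A$ are non-zero. We also prove the function field analogue of Mazur's growth number conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global function field of characteristic $p$, with separable closure $K^s$ and Galois group $G_K$, and let $A$ be an abelian variety over $K$. Given an abelian pro-$p$ extension $L/K$ with group $\Gamma$, put $\La=\ZZ_p[[\Gamma]]$ and let $X_p(A/L)$ be the Pontryagin dual of the flat Selmer group $\Sel_{p^\infty}(A/L)$. For $\Gamma\simeq\ZZ_p^d$, Lai, Longhi, Tan and Trihan \cite{LLTT} proved a functional equation for the characteristic ideal of $X_p(A/L)$. This equation, like the main conjecture, reads $0=0$ unless the module is torsion. Our subject is to decide when it is.

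Over number fields the expected answer is Mazur's growth number conjecture \cite{Maz}. Take a non-CM elliptic curve over $\QQ$ with good ordinary reduction at $p$, and a $\ZZ_p$-extension of an imaginary quadratic field. The rank in the $n$th layer should be $gp^n+O(1)$, where $g=1$ if the extension is anticyclotomic with sign $-1$, and $g=0$ otherwise. These extensions are cut out by characters with values in $1+p\ZZ_p$, given on units by $u\mapsto u^{\kappa_1}\bar u^{\kappa_2}$ when $p$ splits. In characteristic $p$ the role of $1+p\ZZ_p$ is played by the principal units of a local field. We now describe the corresponding characters. For integral exponents they go back to Gross \cite{Gro}.

Fix a place $\nu$ of $K^s$, and let $\fG$ be the group of all automorphisms of the field $K^s$. A \textit{type} of $K$ is a function $\kappa\colon\fG\to\ZZ_p$ which is constant on each coset $\tau G_K$ and vanishes outside finitely many of them. We identify these finitely many cosets with a set $\Sigma$ of embeddings $\tau\colon K\to K^s$, and write $\kappa_\tau\neq0$ for the values. We say $\kappa$ is \textit{anticyclotomic} if there is $c\in\fG$ such that
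$$\kappa(\tau c)=-\kappa(\tau)\quad\text{for all }\tau\in\fG.$$
For $\kappa\ne0$ this means that $\kappa$ comes from a subfield of $K$ having an involution which changes its sign (see \S\ref{su:types}).

Choose a finite extension $\tilde K\subset K^s$ of $K$ containing $\tau(K)$ for all $\tau\in\Sigma$. Let $\Omega$ be its completion at $\nu$ and $U\simeq\ZZ_p^{\mathbb N}$ the group of principal units of $\Omega$. For any field $k$ put $\hat k:=\varprojlim k^\times/k^{\times p^n}$, so that $\hat\Omega\simeq\ZZ_p\times U$. Each $\tau\in\Sigma$ determines a place $w(\tau)$ of $K$ and an embedding $K_{w(\tau)}\to\Omega$. Let $S$ be the set of these places, and for an idele $u$ put
$$\Phi_\kappa(u):=\prod_{\tau\in\Sigma}\tau(u_{w(\tau)})^{\kappa_\tau}\in\hat\Omega .$$
A \textit{Hecke character of type $\kappa$} is a continuous homomorphism $\phi\colon G_K\to U$ which, viewed on the ideles, agrees with $\Phi_\kappa$ on $\prod_w\cO_w^\times$. Every type has a non-zero multiple for which such a $\phi$ exists. The Carlitz cyclotomic towers, over any base field, are examples with all $\kappa_\tau$ equal.

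Let $L$ be the field cut out by $\phi$, and write it as an increasing union of finite extensions $K_n/K$. The \textit{density} of a set of finite order characters of $\Gamma$ is the limit of its proportion in $\Gal(K_n/K)^\vee$. The \textit{growth number} is
$$g(A/L):=\lim_n\frac{\corank_{\ZZ_p}\Sel_{p^\infty}(A/K_n)}{[K_n:K]}.$$
We say $A$ is \textit{potentially ordinary} at $w$ if, over a finite separable extension of $K_w$, it has semistable reduction with ordinary abelian part.

The following theorem is proved in \S\ref{su:proof1}.

\begin{theorem}\label{t:main}
Let $L/K$ be cut out by a Hecke character whose type is not anticyclotomic. Let $A$ be any abelian variety over $K$ which is potentially ordinary at the places of $S$. Then:
\begin{enumerate}
\item some non-zero element of $\La$ kills $\Sel_{p^\infty}(A/L')$ for every intermediate field $L'$. In particular $X_p(A/L)$ is torsion, and so is $X_p(A/L')$ for every intermediate $\ZZ_p^d$-extension containing a certain $\ZZ_p$-extension;
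\item $g(A/L)=0$, and $L(A,\omega,1)\neq0$ for a set of $\omega\in\Gamma^\vee$ of density one;
\item for any $\omega_0\in\Gamma^\vee$ and any $\gamma_1,\dots,\gamma_m\in\Gamma$, there is $\omega\in\Gamma^\vee$ with $\omega(\gamma_i)=\omega_0(\gamma_i)$ for all $i$ and $L(A,\omega,1)\ne0$.
\end{enumerate}
\end{theorem}

In the language of \cite{LLTT}, part (3) says that the vanishing locus contains no $\ZZ_p$-flat of finite codimension. There is no hypothesis on $p$, on the endomorphisms of $A$ or on the Tate--Shafarevich groups.

Now let $K/F$ be a separable quadratic extension. Let $v$ be the place of $F$ below $\nu$, and fix another place $\infty$ of $F$. Consider the types supported on $G_F$, with value $\kappa_1$ on $G_K$ and $\kappa_2$ on the other coset, and the Hecke characters which are trivial on $F_\infty^\times$. They give one tower $L_\kappa$ for each point $(\kappa_1:\kappa_2)\in\mathbb P^1(\QQ_p)$. In \S\ref{su:proof2} we prove the growth number conjecture for these towers.

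\begin{theorem}\label{t:growth}
Let $A$ be an abelian variety over $F$ with $\End_K(A)=\ZZ$ and good ordinary reduction at $v$. Let $W(A/K)$ be its root number over $K$. Then
$$g(A/L_\kappa)=\begin{cases}1&\text{if }\kappa_1+\kappa_2=0\text{ and }W(A/K)=-1,\\ 0&\text{otherwise.}\end{cases}$$
\end{theorem}

Our towers have infinite rank, and the error term $o([K_n:K])$ cannot be replaced by $O(1)$ (Remark \ref{r:unbounded}). The theorems do not decide whether a given $\ZZ_p$-extension inside $L$ has torsion dual Selmer group, and the proofs do not apply to number fields.

For elliptic curves over $\QQ$, the cyclotomic line is understood through the work of Kato and Rohrlich \cite{Kat,Roh}, and the anticyclotomic line through that of Vatsal and Cornut \cite{Vat,Cor}. The remaining lines are open in general, as is the cyclotomic line for a general abelian variety. Over function fields, Ochiai and Trihan \cite{OT} proved torsion for the constant $\ZZ_p$-extension, which our towers never contain. Breuer \cite{Bre} showed that the rank can be unbounded in ring class towers. For semistable elliptic curves, Tan \cite{Tan} proved that torsion is equivalent to the non-vanishing of his $p$-adic $L$-function, and Tan, Trihan and Tsoi \cite{TTT} proved the main conjecture under a hypothesis on $\mu$-invariants.

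Our proof starts as in the generic vanishing theorem of Green and Lazarsfeld \cite{GL}: at a general character, every Selmer class deforms to first order. As with universal norms in Mazur and Tate \cite{MT}, this forces a $U$-valued height to vanish. We handle this step with Nekov\'a\v r's Selmer complexes \cite{Nek}. We then exclude the vanishing by a transcendence argument. Modulo $p^n$th powers the local heights lie in $K^s$, so a relation among them has Galois conjugates. This device appears in Voloch's work on Tate parameters \cite{Vol}. For a general character the conjugate abelian varieties have independent Kummer extensions, unless the type is anticyclotomic, and the relation breaks into its separate terms.

\section{Preparations}

\subsection{Iwasawa algebras}
Let $\Gamma\neq1$ be a torsion-free abelian pro-$p$ group. It is a product of copies of $\ZZ_p$, and $\ZZ_p[[\Gamma]]$ is a domain. We write $\Gamma^\vee$ for its group of finite order characters.

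\begin{lemma}\label{l:line}
Let $f\in\ZZ_p[[\Gamma]]$ be non-zero. There are a surjection $\lambda\colon\Gamma\to\ZZ_p$ and an integer $l$ such that, for every $\omega\in\Gamma^\vee$, at most $l$ elements $\zeta\in\mu_{p^\infty}$ satisfy $(\omega\zeta^\lambda)(f)=0$. In particular the zeros of $f$ have density $0$.
\end{lemma}

\begin{proof}
We may assume that $p\nmid f$. Then $f$ has non-zero image in $\FF_p[[\ZZ_p^d]]$ for some quotient $\ZZ_p^d$ of $\Gamma$. This image lies in only finitely many of the prime ideals $(\gamma-1)$ with $\gamma$ primitive, so we can lower $d$ until $d=1$. Let $l$ be the order of the resulting power series. Twisting by $\omega$ does not change its reduction, and Weierstrass preparation gives the bound.
\end{proof}

\subsection{Types}\label{su:types}
In characteristic $p$ the group $\hat k$ is torsion-free, and
\begin{equation}\label{e:sep}
\hat k\longrightarrow\widehat{k'}\ \text{ is injective if $k'/k$ is separable.}
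\end{equation}
This applies to $\Omega/\tilde K$ (compare \cite{Kis}) and to $\Omega^s/K^s$, because a uniformizer taken from $\tilde K$ is a $p$-basis of all four fields.

The unit ideles have finite index image in the group of idele classes of degree zero, and $\Phi_\kappa$ kills the constants. Hence a non-zero multiple of $\kappa$ is the type of a Hecke character. Two characters of the same type differ by $\gamma^{\deg}$ for some $\gamma\in U$. The restriction of $\phi$ to a finite separable extension of $K$ has the same type $\kappa$, after enlarging $\Omega$. For $\tau\in\Sigma$, lifted to $\fG$, the character
$$\phi^\tau\colon G_{\tilde K}\longrightarrow U,\qquad \sigma\longmapsto\phi(\tau^{-1}\sigma\tau),$$
has type $\kappa(\,\cdot\,\tau)$.

Suppose $\kappa\neq0$. The group of $\sigma\in\fG$ with $\kappa(\,\cdot\,\sigma)=\kappa$ contains $G_K$ with finite index, because one of its cosets lies in the support of $\kappa$. By Artin's lemma it equals $G_{K_1}$ for a subfield $K_1$ over which $K$ is finite and separable. In the same way $\kappa(\,\cdot\,\sigma)=\pm\kappa$ defines a subfield of $K_1$, which has index two exactly when $\kappa$ is anticyclotomic. We say $\kappa$ is \textit{primitive} if $K_1=K$. If $\kappa$ is primitive and not anticyclotomic, the types $\pm\kappa(\,\cdot\,\tau)$, $\tau\in\Sigma$, are pairwise distinct.

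\begin{lemma}\label{l:rank}
If $\kappa\ne0$, then $\Phi_\kappa(\prod_w\cO_w^\times)$ has infinite rank over $\ZZ_p$.
\end{lemma}

\begin{proof}
Since $S$ is finite, it suffices to show that the $\ZZ_p$-span of $\Phi_\kappa(K^\times)$ has infinite rank. By \eqref{e:sep} we can compute this span in the $p$-adic completion of $\tilde K^\times$. Each of its elements has a divisor with finite support. Let $z$ be a place of $\tilde K$ whose pull-backs to $K$ by the $\tau\in\Sigma$ are pairwise distinct. By weak approximation, $z$ occurs in the divisor of some $\Phi_\kappa(u)$. So we need infinitely many such $z$.

View the curves attached to $K$ and $\tilde K$ over $\FF_p$. For suitable large $N$ the second one has $\gg p^N$ points $P$ over $\FF_{p^N}$. Suppose the images of $P$ under $\tau\ne\tau'$ lie over the same place. After exchanging $\tau$ and $\tau'$ if necessary, they differ by the $m$th power of Frobenius, with $0\le m\le N/2$. Now $\tau\neq(\tau')^{p^m}$, since $K^s/\tau(K)$ is separable. Hence, with boundedly many exceptions, $P$ is a zero of a non-zero function $\tau(t)-\tau'(t)^{p^m}$, with $t$ in a fixed finite set of generators of $K$. This excludes only $O(p^{N/2})$ points.
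\end{proof}

\subsection{Ordinary abelian varieties}\label{su:ord}
All cohomology is flat cohomology. Godement resolutions on a big fppf site give cochain complexes $C^\bullet(Y,N)$ which are functorial in the scheme $Y$, exact in the sheaf $N$, and have natural cup products (see \cite{DH}). For a $p$-adic system of sheaves we use the projective limit of these complexes.

Let $B/K$ be an ordinary abelian variety, with dual $B^t$. Its Tate module $T=(B[p^n])_n$ has over $K$ a connected-\'etale sequence
$$0\longrightarrow T^0\longrightarrow T\longrightarrow T^{\et}\longrightarrow0 .$$
We write $x\mapsto\bar x$ for the projection to $T^{\et}$, and $V=V(B):=\QQ_p\otimes T^{\et}$, a representation of $G_K$. A prime denotes the same objects for $B^t$. The Weil pairing vanishes on $T^0\times T'^0$ and makes $T^0$ the Cartier dual of $T'^{\et}$. Hence
\begin{equation}\label{e:mult}
\coh^1(K,T^0)\hookrightarrow\coh^1(K^s,T^0)=\Hom(T'^{\et},\widehat{K^s}).
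\end{equation}
The first map is injective because a connected finite group scheme has only one point over $K^s$. The boundary map $\delta$ of the sequence above defines the Serre--Tate form
$$q\colon T^{\et}\times T'^{\et}\longrightarrow\widehat{K^s},\qquad q(\alpha,\beta):=\delta\alpha\cup\beta .$$
We extend it to $V\times V'$. Finally put
$$\cS(B):=\QQ_p\otimes\varprojlim_n\Sel_{p^n}(B/K).$$
If $B$ has good reduction on an open subset $Y$ of the curve of $K$, then $\cS(B)$ consists of the classes in $\QQ_p\otimes\coh^1(Y,T)$ which are Kummer classes at the missing places.

\begin{lemma}\label{l:local}
If $B$ is potentially ordinary at $w$, then the maps
$$B(K_w)\longrightarrow\coh^1(K_w,T^{\et}),\qquad \coh^1(K_w,B[p^\infty]^0)\longrightarrow\coh^1(K_w,B)$$
have finite image. Thus $x\in\QQ_p\otimes\coh^1(K_w,T)$ is a Kummer class if and only if $\bar x=0$.
\end{lemma}

\begin{proof}
Let $k/K_w$ be a finite Galois extension over which $B$ is semistable. The formal group over $\cO_k$ is of multiplicative type, so the Kummer classes of its points come from $T^0$. Therefore an open subgroup of $B(K_w)$ maps into the finite group $\coh^1(\Gal(k/K_w),\coh^0(k,T^{\et}))$. This proves the first claim.

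By local duality \cite[III.7.8]{Mil}, $\coh^1(K_w,B)$ is dual to $B^t(K_w)$. The image of the second map kills every point whose Kummer class comes from $T'^0$. By the first claim for $B^t$, these points form a subgroup of finite index.
\end{proof}

\section{Selmer groups of twists}

\subsection{Idempotents of the endomorphism ring}
Let $B/K$ be ordinary, and let $Y$ be an open subset of the curve of $K$ on which it has good ordinary reduction. For a $p$-divisible group $M$ over $Y$, let $\DD(M)$ be its contravariant Dieudonn\'e $F$-isocrystal. We use the following results.
\begin{enumerate}
\item[(D-1)] The functor $\DD$ is fully faithful up to isogeny, and $\End_K(B[p^\infty])=\ZZ_p\otimes\End_K(B)$ (de Jong \cite{dJ95,dJ98}).
\item[(D-2)] Overconvergent $F$-isocrystals form a full subcategory of the convergent ones \cite{Ked}. It contains $\DD(M)$ if $M$ is potentially semistable at the places outside $Y$ \cite{Tri}. In this subcategory $\DD(B[p^\infty])$ is semisimple \cite{Pal}.
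\item[(D-3)] Let $\cM$ be overconvergent with constant slopes, and let $\mathcal N\ne0$ be a convergent subobject. The smallest overconvergent subobject containing $\mathcal N$, called its \textit{hull}, has the same first step of the slope filtration as $\mathcal N$ (Tsuzuki \cite{Tsu}, D'Addezio \cite{DA}).
\end{enumerate}
For rational points, the argument in part (2) below is due to Ambrosi \cite{Amb}.

\begin{lemma}\label{l:idem}
Let $e$ be a primitive idempotent of $\QQ_p\otimes\End_K(B)$ with $eV\neq0$. Then:
\begin{enumerate}
\item $eV$ is irreducible, and its endomorphisms come from $e(\QQ_p\otimes\End_K(B))e$;
\item the map $e\cS(B)\to\coh^1(K,eV)$ is injective;
\item if also $e^tV'\neq0$, then $q(eV,e^tV')\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
After an isogeny we may assume that $e$ is integral. Put $M=eB[p^\infty]$ and $\cM=\DD(M)$. By (D-1) and (D-2), $\cM$ is irreducible as an overconvergent $F$-isocrystal. Its unit-root part $\cM_0=\DD(M^{\et})$ corresponds to the dual of the representation $eV$.

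(1) The hull of a non-zero subobject of $\cM_0$ is $\cM$, so the subobject is $\cM_0$ by (D-3). Next, take the graph of an endomorphism of $\cM_0$. By (D-3) its hull in $\cM\oplus\cM$ is a proper subobject, and hence is the graph of an endomorphism of $\cM$.

(2) A multiple of $x\in e\cS(B)$ defines an extension $M_x$ of $\QQ_p/\ZZ_p$ by $M$ over $Y$. Take a further multiple. Then at each missing place, after a finite extension, $x$ is the Kummer class of a point of the formal group of the semistable model. So $M_x$ is potentially semistable, and
$$0\longrightarrow\mathbf 1\longrightarrow\DD(M_x)\longrightarrow\cM\longrightarrow0$$
is a sequence of overconvergent $F$-isocrystals. If $\bar x=0$, then $\cM_0$ lifts to a subobject of $\DD(M_x)$. By (D-3) its hull does not contain $\mathbf 1$, and therefore maps isomorphically onto $\cM$. The sequence splits, and $x=0$ by (D-1).

(3) If the form vanishes, the connected-\'etale sequence of $M$ splits over $K^s$. The splitting is unique, so it is defined over $K$. Both summands are non-zero, and by (D-1) this contradicts the primitivity of $e$.
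\end{proof}

\subsection{Duality}\label{su:dual}
We recall the crystalline description of $\cS(B)$ from Kato and Trihan \cite[\S3.5]{KT} and Trihan and Yasuda \cite{TY}. Let $I(B)$ be the generalized $1$-eigenspace of the normalized Frobenius $\varphi$ on the first rigid cohomology with coefficients in the Dieudonn\'e isocrystal. It is a $\QQ_p$-vector space, functorial in $B$, and
$$\dim I(B)=\ord_{s=1}L(B,s),\qquad I(B)^{\varphi=1}=\cS(B).$$
Poincar\'e duality gives a perfect $\varphi$-invariant pairing $I(B)\times I(B^t)\to\QQ_p$. Dual homomorphisms are adjoint for it, and a polarization makes it symmetric.

We draw two consequences. First, $\cS(B)=0$ implies $L(B,1)\neq0$. Second, an automorphism and its contragredient have fixed spaces of the same dimension. So for each idempotent $e\in\QQ_p\otimes\End_K(B)$,
\begin{equation}\label{e:dual}
\dim e\,\cS(B)=\dim e^t\cS(B^t).
\end{equation}

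\subsection{The framed Selmer module}\label{su:framed}
From now on $\phi$ is a Hecke character of type $\kappa\ne0$, and $A$ is potentially ordinary at $S$. In particular $A$ is ordinary. We identify $\Gamma$ with the image of $\phi$ in $U$. Let $Z$ be the set of bad places of $A$ outside $S$, and let $Y$ be the affine curve obtained by removing $S\cup Z$.

\subsubsection{}
For a finite extension $K'\subset L$ of $K$, let $Y'$ be the corresponding \'etale cover of $Y$. Consider the mapping fibre of
$$C^\bullet(Y',A[p^\infty])\longrightarrow\bigoplus_{w\in S}C^\bullet(K'\otimes_KK_w,A[p^\infty]^{\et}).$$
Let $\cF(K')$ be the subgroup of its $\coh^1$ formed by the classes which die in $\coh^1(K'_z,A)$ for all $z$ above $Z$. Put $\cF=\varinjlim\cF(K')$, and let $X$ be the Pontryagin dual of $\cF$.

The mapping fibre has $\coh^0=0$, because $A[p^\infty]^0$ has no non-zero point over a field. By the Hochschild--Serre spectral sequence its $\coh^1$ satisfies Galois descent. In particular $\cF(K')\subset\cF$.

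\begin{lemma}\label{l:fg}
The $\La$-module $X$ is finitely generated. For every intermediate field $L'$, the group $\Sel_{p^\infty}(A/L')$ is a subquotient of $\cF$.
\end{lemma}

\begin{proof}
By descent $\cF^\Gamma$ maps to $\coh^1(Y,A[p^\infty])$, and the kernel is a quotient of $\bigoplus_w A[p^\infty]^{\et}(K_w)$. Its image in $\coh^1(K_w,A)$ is finite for $w\in S$, by Lemma \ref{l:local}. For $z\in Z$ the image consists of unramified classes, which form a finite group \cite[I.3.8]{Mil}. Since $\Sel_{p^\infty}(A/K)$ is cofinitely generated, so is $\cF^\Gamma$. Now apply Nakayama's lemma.

By Lemma \ref{l:local} again, $A(K'_w)\otimes\QQ_p/\ZZ_p$ maps to zero in $\coh^1(K'_w,A[p^\infty]^{\et})$ for $w$ above $S$. So every Selmer class over $K'$ comes from $\cF(K')$.
\end{proof}

\subsubsection{}
Let $\chi\in\Gamma^\vee$ take values in $\cO=\ZZ_p[\mu_{p^m}]$, and let $E$ be the fraction field of $\cO$. Let $A_\chi$ be the twist of $A\otimes\ZZ[\mu_{p^m}]$ by $\chi$. We let $\cO$ act on the Tate module of $A_\chi^t$ by dual endomorphisms, so that the Weil pairing is $\cO$-balanced. The number $s(\chi):=\dim_E\cS(A_\chi)$ does not depend on $m$, and
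\begin{equation}\label{e:sum}
\corank_{\ZZ_p}\Sel_{p^\infty}(A/K')=\sum_{\chi\in\Gal(K'/K)^\vee}s(\chi).
\end{equation}

For $\lambda\colon\Gamma\to\ZZ_p$, let $\cE_\lambda$ be $\ZZ_p[\varepsilon]/(\varepsilon^2)$ with $\gamma$ acting as $1+\lambda(\gamma)\varepsilon$. Let $R$ be either $\cO(\chi)$, or $\cO(\chi)\otimes\cE_\lambda$ with $\lambda$ trivial on the decomposition groups at $Z$. Over $K_z$, $z\in Z$, the system $T(A)\otimes R$ is then the Tate module of $A_\chi$ or of $A_\chi^2$.

A \textit{framing} of a $1$-cocycle $x$ over a field $k$ is a $0$-cochain $\bar a$ over $k$, with values in the \'etale quotient, such that $d\bar a=\bar x$. A \textit{framed cocycle} is a $1$-cocycle over $Y$ which is Kummer at $Z$, together with a framing $\bar a_w$ over $K_w$ for each $w\in S$. Its class is taken in the cohomology of the mapping fibre. We have, functorially in $R$,
\begin{equation}\label{e:control}
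\Hom_\La(X,R)=\{\text{classes of framed cocycles with values in }T(A)\otimes R\}.
\end{equation}
Indeed, descent identifies $(\cF\otimes R)^\Gamma$ with the group of classes for $A[p^\infty]\otimes R$ which become Kummer over $L$ at $Z$. Now take Tate modules. The finite groups of unramified classes at $Z$ disappear in the limit.

By Lemma \ref{l:local}, forgetting the framings gives a surjection
\begin{equation}\label{e:forget}
\Hom_\La(X,E(\chi))\longrightarrow\cS(A_\chi),
\end{equation}
whose kernel is a quotient of $\bigoplus_{w\in S}\coh^0(K_w,V(A_\chi))$.

\subsubsection{}
Let $C\subset U$ be a finitely generated $\ZZ_p$-submodule with $U/C$ torsion-free. Every finite subset of $U$ lies in such a $C$. We call $C$ \textit{large} if it contains the images of the decomposition groups at $Z$. Let $\Gamma_C$ be the image of $\Gamma$ in $U/C$, put $\La_C=\ZZ_p[[\Gamma_C]]$, and let $r_C$ be the rank of $X_C:=\La_C\otimes_\La X$. The rank $r$ of $X$ itself satisfies $r\le r_C$.

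\begin{proposition}\label{p:generic}
There is a non-zero $f\in\La_C$ such that every $\chi\in\Gamma_C^\vee$ with $\chi(f)\neq0$ has the following properties.
\begin{enumerate}
\item $s(\chi)=r_C$.
\item Suppose $C$ is large and let $\lambda\in\Hom(U/C,\ZZ_p)$. Then every framed cocycle with values in $T(A_\chi)$ has a non-zero multiple which lifts to a framed cocycle with values in $T(A_\chi)\otimes\cE_\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $f_0\ne0$ such that $X_C[1/f_0]$ is free. For each $w\in S$, apply Lemma \ref{l:rank} to the part of $\kappa$ supported on the $\tau$ with $w(\tau)=w$. It gives $\sigma_w\in G_{K_w}$ whose image $\gamma_w$ in $\Gamma_C$ is non-trivial. Put
$$f:=f_0\prod_{w\in S}\det\big(1-\gamma_w\sigma_w\mid T^{\et}(A)\big)\neq0 .$$
If $\chi(f)\ne0$, then \eqref{e:forget} is bijective and its source has dimension $r_C$. This proves (1).

Moreover $f_0$ acts invertibly on $E(\chi)\otimes\cE_\lambda$, so every homomorphism $X_C\to E(\chi)$ lifts to that module. By \eqref{e:control} this proves (2) for classes. Reduction modulo $\varepsilon$ is surjective on cochains, so it also holds for cocycles.
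\end{proof}

\begin{corollary}\label{c:growth}
We have $s(\chi)=r$ for a set of $\chi$ of density one, and $g(A/L)=r$.
\end{corollary}

\begin{proof}
Take $C$ trivial, and use Lemma \ref{l:line} and \eqref{e:sum}. By \eqref{e:forget}, $s(\chi)$ never exceeds the number of generators of $X$.
\end{proof}

\section{The height pairing}

In this section the groups $\hat k$ and $U$ are written additively.

\subsection{Local symbols}
Let $B/K$ be ordinary and let $k$ be a field over $K$. Take $1$-cocycles $x$, $y$ over $k$ with values in $T$, $T'$, and a $1$-cochain $\epsilon$ with values in $\ZZ_p(1)$ such that $d\epsilon=x\cup y$. Let $\bar a$, $\bar b$ be framings of $x$, $y$. Lift them to cochains $a$, $b$ with values in $T$, $T'$, and put
$$x^+:=x-da,\qquad y^+:=y-db .$$
These cocycles take values in $T^0$ and $T'^0$, so $x^+\cup y^+=0$. Therefore
\begin{equation}\label{e:cup}
x\cup y=d(a\cup y-x^+\cup b),
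\end{equation}
and we can define
$$\eta(\bar a,\bar b):=[\,\epsilon-a\cup y+x^+\cup b\,]\in\coh^1(k,\ZZ_p(1))=\hat k .$$
Changing $a$ by a cochain $a^0$ with values in $T^0$ changes the cocycle by $-d(a^0\cup b)$. Changing the lift $b$ has no effect. Thus $\eta$ is well defined, and it is functorial in $k$.

If $k$ is separably closed, the framings of $x$ and $y$ form torsors under $T^{\et}$ and $T'^{\et}$. Expanding the definition gives
\begin{equation}\label{e:expand}
\eta(\bar a+\alpha,\bar b+\beta)=\eta(\bar a,\bar b)+[x^+]\cup\beta-\alpha\cup[y^+]-q(\alpha,\beta).
\end{equation}

\subsection{Vanishing of the height}\label{su:vanish}
Fix a large $C$, and $f$ as in Proposition \ref{p:generic}. Let $C'\subset\hat\Omega$ be the $\ZZ_p$-module generated by $C$ and the elements $\Phi_\kappa(\pi_w)-\phi(\pi_w)$, where $\pi_w$ is a uniformizer at $w\in S$. Let $n$ be the rank of $C'$.

Take $\chi_0,\dots,\chi_n\in\Gamma_C^\vee$ with $\chi_j(f)\ne0$, all with values in the same ring $\cO$. Put $B_j=A_{\chi_j}$ and $B=\prod_jB_j$. Let $x$ and $y$ be framed cocycles with values in $T(B)$ and $T(B^t)$.

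The class of $x\cup y$ in $\coh^2(Y,\ZZ_p(1))$ has trivial local invariants. At $S$ this follows from \eqref{e:cup}, and at $Z$ from the orthogonality of Kummer classes. So the class lies in the finite group $\ZZ_p\otimes\Pic(Y)$. After multiplying $x$ by the order of this group, we can write $x\cup y=d\epsilon$ over $Y$. The framings then give elements $\eta_w\in\widehat{K_w}$ for $w\in S$. Define
$$\theta(x,y):=\sum_{\tau\in\Sigma}\kappa_\tau\,\tau(\eta_{w(\tau)})\in\hat\Omega .$$

\begin{proposition}\label{p:vanish}
For every choice of $\epsilon$ we have $\theta(x,y)\in C'$.
\end{proposition}

\begin{proof}
Let $\lambda\in\Hom(U/C,\ZZ_p)$. We claim that
\begin{equation}\label{e:recip}
\sum_{w\in S}\lambda(\phi(\eta_w))=0 .
\end{equation}
We may multiply $x$ and $\epsilon$ by a non-zero integer. So by Proposition \ref{p:generic}(2) we may assume that $x$ lifts to a framed cocycle $\tilde x$ with values in $T\otimes\cE_\lambda$. Lift $\epsilon$ to a cochain $\tilde\epsilon$ with values in $\cE_\lambda(1)$. Then
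$$\tilde x\cup y-d\tilde\epsilon=\varepsilon\rho$$
for a $2$-cocycle $\rho$ over $Y$ with values in $\ZZ_p(1)$. The invariants of $\rho$ at the places of $S\cup Z$ add up to zero.

At $z\in Z$ the module $\cE_\lambda$ is split, and $\tilde x=x+\varepsilon x'$ with $x'$ Kummer. The class of $\rho$ is that of $x'\cup y$, which vanishes.

At $w\in S$, formula \eqref{e:cup} for $\tilde x$ gives
$$\varepsilon\rho=-d(\tilde\epsilon-\tilde a\cup y+\tilde x^+\cup b).$$
The cochain in parentheses lifts a cocycle representing $\eta_w$. So the class of $\rho$ is, up to a sign independent of $w$, the cup product of $\lambda\circ\phi\in\coh^1(K_w,\ZZ_p)$ with $\eta_w$. By local class field theory this cup product has invariant $\pm\lambda(\phi(\eta_w))$. This proves \eqref{e:recip}.

Since $U/C$ is torsion-free, it follows that $\sum_w\phi(\eta_w)\in C$. As $\phi$ and $\Phi_\kappa$ agree on units, this sum differs from $\theta(x,y)$ by an element of $C'$.
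\end{proof}

\subsection{Galois conjugates}\label{su:conj}
Keep the notation of \S\ref{su:vanish}, and take any $x_j\in\cS(B_j)$ and $y_j\in\cS(B_j^t)$. A superscript $\tau$ denotes base change along $\tau\colon K\to\tilde K$. Consider the $E$-linear representation of $G_{\tilde K}$
$$\VV:=\bigoplus_{\tau\in\Sigma}\bigoplus_{j=0}^n\big(V(B_j)^\tau\oplus V(B_j^t)^\tau\big)$$
and the class $\xi:=(\bar x_j^\tau,\bar y_j^\tau)_{\tau,j}\in\coh^1(\tilde K,\VV)$. On the subgroup of $G_{\tilde K}$ acting trivially on $\VV$, the class $\xi$ is a homomorphism. Let $H\subset\VV$ be the $E$-span of its image. It is a subrepresentation.

\begin{proposition}\label{p:conj}
There are $t_0,\dots,t_n\in E$, not all zero, such that every $(\alpha_{\tau j},\beta_{\tau j})\in H$ satisfies
\begin{align}
\sum_{\tau,j}\kappa_\tau\,q^\tau(t_j\alpha_{\tau j},\beta_{\tau j})&=0,\label{e:quad}\\
\sum_{\tau,j}\kappa_\tau\big(x^+_{\tau j}\cup t_j\beta_{\tau j}-t_j\alpha_{\tau j}\cup y^+_{\tau j}\big)&=0.\label{e:lin}
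\end{align}
Here $x^+_{\tau j}$ and $y^+_{\tau j}$ are certain classes over $K^s$, with values in the connected parts, which map to $x_j^\tau$ and $y_j^\tau$.
\end{proposition}

\begin{proof}
After scaling, represent $x=(x_j)$ and $y=(y_j)$ by framed cocycles, using Lemma \ref{l:local}. Scale again so that for all $t\in\cO^{n+1}$ we have $tx\cup y=d\epsilon_t$, and choose $\epsilon_t$ to be $\ZZ_p$-linear in $t$. By Proposition \ref{p:vanish}, $t\mapsto\theta(tx,y)$ is a $\ZZ_p$-linear map from $\cO^{n+1}$ to $C'\simeq\ZZ_p^n$. Each of its $n$ coordinates is the trace of an $E$-linear form. Hence there is $t\ne0$ with
$$\theta(stx,y)=0\quad\text{for all }s\in\cO .$$

For a field $k\supset\tilde K$, let $\cT(k)$ be the set of families $(\bar a_\tau,\bar b_\tau)_{\tau\in\Sigma}$ of framings of $x^\tau$ and $y^\tau$ over $k$. Using the cocycles $stx^\tau$, $y^\tau$ and the cochains $\epsilon_{st}^\tau$, define
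$$\Theta_s\colon\cT(k)\longrightarrow\hat k,\qquad \Theta_s:=\sum_\tau\kappa_\tau\,\eta(st\bar a_\tau,\bar b_\tau).$$
This map is functorial in $k$. The framings at $S$, pulled back along the embeddings $K_{w(\tau)}\to\Omega$, give a point $P\in\cT(\Omega)$, and $\Theta_s(P)=\theta(stx,y)=0$.

The sets $\cT(K^s)$ and $\cT(\Omega^s)$ are torsors under the same lattice in $\VV$, so they coincide. We may therefore view $P$ as a point of $\cT(K^s)$. By \eqref{e:sep} the equation $\Theta_s(P)=0$ holds in $\widehat{K^s}$. Since $\Theta_s$ commutes with the action of $G_{\tilde K}$, we obtain
$$\Theta_s(\sigma P)=0\quad\text{for all }\sigma\in G_{\tilde K}.$$

Up to sign, the cocycle $\sigma\mapsto\sigma P-P$ represents $\xi$. Let $H_0$ be the group of its values on the $\sigma$ acting trivially on $\VV$. Then $\Theta_s$ vanishes on $P+H_0$. By \eqref{e:expand}, for $h\in H_0$,
$$0=\Theta_s(P+h)=\ell(sh)-Q(sh,h).$$
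Here $\ell$ is the linear form in \eqref{e:lin}, and
$$Q(h,h'):=\sum_{\tau,j}\kappa_\tau q^\tau(t_j\alpha_{\tau j},\beta'_{\tau j})$$
for $h=(\alpha,\beta)$ and $h'=(\alpha',\beta')$. Replacing $h$ by $-h$ shows that both terms vanish. So $\ell$ vanishes on $H=EH_0$.

Polarizing the second term gives $Q(sh,h')+Q(sh',h)=0$ for $h,h'\in H_0$ and $s\in\cO$. As $Q$ is $\cO$-balanced, $Q(h,h')+Q(h',h)=0$ holds on all of $H$. This gives \eqref{e:quad}.
\end{proof}

\subsection{The size of $H$}
Let $N\subset G_{\tilde K}$ be the subgroup acting trivially on all $V(A)^\tau$ and $V(A^t)^\tau$. Take each $\chi_j$ to be the restriction of a character of $U/C$, denoted by the same letter. Then $N$ acts on $V(B_j)^\tau$ by the scalars $\chi_j\circ\phi^\tau$, and on $V(B_j^t)^\tau$ by their inverses.

\begin{lemma}\label{l:choice}
We can choose the $\chi_j$ with $\chi_j(f)\ne0$ so that all these characters of $N$ are non-trivial, and two of them agree only if they have the same $j$ and the same type $\pm\kappa(\,\cdot\,\tau)$. For such a choice, $H$ is the sum of its intersections with the eigenspaces of $N$, and $\xi$ vanishes in $\coh^1(\tilde K,\VV/H)$.
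\end{lemma}

\begin{proof}
Let $\psi$ run over the quotients of two characters $(\phi^\tau)^{\pm1}$ of different types. By Lemma \ref{l:rank}, $\psi(G_{\tilde K})$ has infinite rank. The group $G_{\tilde K}/N$ is a compact $p$-adic Lie group, hence topologically finitely generated. So there is $\gamma_\psi\in\psi(N)$ outside $C$.

Apply Lemma \ref{l:line} to $f\prod_\psi(\gamma_\psi-1)\in\ZZ_p[[U/C]]$. We get $\lambda$ such that homomorphisms $\pm\lambda\circ\phi^\tau|_N$ of different types are different, and in particular non-zero. Now take $\chi_j=\zeta_j^\lambda$, where the orders of the roots of unity $\zeta_j$ are large and increase rapidly with $j$.

The subrepresentation $H$ decomposes under $N$. The image of $\xi$ in $\coh^1(\tilde K,\VV/H)$ is inflated from the image of $G_{\tilde K}$ in $\mathrm{GL}(\VV)$. In that group the image of $N$ is a finite central subgroup without non-zero invariants on $\VV/H$. Hence the class vanishes.
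\end{proof}

\section{Proofs of the theorems}

\subsection{The proof of Theorem \ref{t:main}}\label{su:proof1}

\begin{proposition}\label{p:zero}
If $\kappa$ is not anticyclotomic, then $r_C=0$ for every $C$.
\end{proposition}

\begin{proof}
Enlarging $C$ can only increase $r_C$, so we enlarge it freely.

First suppose that $\kappa$ is primitive, and assume $r_C>0$. Choose the $\chi_j$ as in Lemma \ref{l:choice}. By Proposition \ref{p:generic}(1), $\cS(B_j)\neq0$. By \eqref{e:dual} there are a primitive idempotent $e_j\in\QQ_p\otimes\End_K(B_j)$ and non-zero classes
$$x_j\in e_j\cS(B_j),\qquad y_j\in e_j^t\cS(B_j^t).$$
Apply Proposition \ref{p:conj}, and fix $j$ with $t_j\neq0$ and $\tau\in\Sigma$. Write $e=e_j$, $V=V(B_j)$ and $V'=V(B_j^t)$, and identify $K$ with $\tau(K)$.

We claim that $H$ contains the subspace $eV\oplus e^tV'$ of the $(\tau,j)$-component of $\VV$. The types $\pm\kappa(\,\cdot\,\tau)$ are pairwise distinct, so the eigenspaces of $N$ are the individual summands of $\VV$. By Lemma \ref{l:choice}, $\bar x_j$ therefore dies in $\coh^1(\tilde K,V/(V\cap H))$.

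Suppose $eV\ne0$, and let $N_0$ be the kernel of the action of $G_K$ on $V$. The $\QQ_p$-span of $\bar x_j(N_0)$ is a subrepresentation of $eV$. It lies in $H$, because $N_0\cap G_{\tilde K}$ has finite index in $N_0$. Now $\bar x_j\ne0$ by Lemma \ref{l:idem}(2), while $\coh^1(G_K/N_0,V)=0$ since $G_K/N_0$ contains a non-trivial scalar. So the span is non-zero, and it equals $eV$ by Lemma \ref{l:idem}(1). The same argument applies to $e^tV'$, and the claim follows.

Since $H$ is an $E$-vector space and $\kappa_\tau t_j\ne0$, equations \eqref{e:quad} and \eqref{e:lin} now give
$$q(eV,e^tV')=0,\qquad x^+_{\tau j}\cup e^tV'=0,\qquad eV\cup y^+_{\tau j}=0 .$$
By Lemma \ref{l:idem}(3), either $eV=0$ or $e^tV'=0$. In the first case the $e$-part of the Tate module is connected, and $ex^+_{\tau j}$ is the restriction of $x_j$ to $K^s$. The second equation and \eqref{e:mult} then give $x_j=0$. In the other case the third equation gives $y_j=0$. Both are contradictions.

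In general, let $K_1$ be as in \S\ref{su:types}. Let $\phi_1$ be a Hecke character of $K_1$ of type $m\kappa$, for some integer $m>0$. This type is primitive. The Weil restriction $A_1$ of $A$ to $K_1$ is potentially ordinary at the places attached to $\phi_1$, since all places of $K$ above them lie in $S$. After enlarging $C$ we have $\phi_1|_{G_K}=\phi^m$ modulo $C$.

Let $f_1$ be the element of Proposition \ref{p:generic} for $A_1$ and $\phi_1$. By Lemma \ref{l:line} there is $\chi\in(U/C)^\vee$ with $\chi(f_1)\ne0$ and $\chi^m(f)\ne0$. The primitive case and Shapiro's lemma give $r_C=s(\chi^m)=0$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{t:main}}]
By Proposition \ref{p:zero}, the finitely generated module $X$ has rank zero. So a non-zero element of $\La$ kills $\cF$, and by Lemma \ref{l:fg} it kills all the Selmer groups. By Lemma \ref{l:line} it has non-zero image in the Iwasawa algebra of some intermediate $\ZZ_p$-extension. This proves (1).

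If $s(\omega)=0$, then $L(A_\omega,1)\neq0$ by \S\ref{su:dual}. The function $L(A_\omega,s)$ is a product of twisted $L$-functions, each holomorphic at $s=1$, and $L(A,\omega,s)$ is one of them. Hence $L(A,\omega,1)\ne0$, and (2) follows from Corollary \ref{c:growth}.

For (3), take $C$ containing the $\gamma_i$, and apply Propositions \ref{p:zero} and \ref{p:generic} to the abelian variety $A_{\omega_0}$, which is again potentially ordinary at $S$. We get $\chi$ trivial on the $\gamma_i$ with $s(\omega_0\chi)=0$. Take $\omega=\omega_0\chi$.
\end{proof}

\subsection{The proof of Theorem \ref{t:growth}}\label{su:proof2}
Let $K/F$ and $A$ be as in Theorem \ref{t:growth}, and let $c$ generate $\Gal(K/F)$. An element of $\fG$ which changes the sign of $\kappa$ preserves its support, and so lies in $G_F$. Thus $\kappa$ is anticyclotomic exactly when $\kappa_1+\kappa_2=0$. By Theorem \ref{t:main} we may assume this.

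The restriction of $\phi$ to the ideles of $F$ is then unramified and trivial on $F_\infty^\times$. Since $U$ is torsion-free, it is trivial. In particular $\phi^c=\phi^{-1}$.

\begin{lemma}\label{l:parity}
For every $\omega\in\Gamma^\vee$ we have $(-1)^{s(\omega)}=W(A/K)$.
\end{lemma}

\begin{proof}
We follow the parity argument of \cite{TY}. The field $K'$ cut out by $\omega$ is dihedral over $F$. Apply \S\ref{su:dual} to $A/K'$. The $\omega$-eigenspace of $E\otimes I(A/K')$ carries the non-degenerate symmetric form $\langle x,cy\rangle$, and $\varphi$ is a unipotent isometry of it. Its Jordan blocks of even size occur in pairs. So the dimension $s(\omega)$ of its fixed space has the parity of the dimension of the eigenspace. The latter is $\ord_{s=1}L(A/K,\omega,s)$, because both numbers are constant on the Galois orbit of $\omega$ and have the same sum over it.

It remains to see that the root number of $A\otimes\mathrm{Ind}_{K/F}\,\omega$ does not depend on $\omega$. The induced representation is orthogonal, and its determinant is the quadratic character $\eta_{K/F}$. At a place $z$ of $F$ which splits in $K$, or where $A$ has good reduction, the local root number is $\eta_{K/F,z}(-1)^{\dim A}$. At any other place $z$, the character $\phi$ is trivial on the subgroup $F_z^\times\cO_{K_z}^\times$ of finite index in $K_z^\times$, and hence on $K_z^\times$.
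\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{t:growth}}]
By Corollary \ref{c:growth} and Lemma \ref{l:parity}, it suffices to prove that $r_C\le1$ for a large $C$.

Since $\End_K(A)=\ZZ$, Lemma \ref{l:idem} shows that $V(A)$ and $V(A^t)$ are absolutely irreducible and that $q\neq0$. The kernels of $q$ are subrepresentations, so $q$ is non-degenerate. It is then also non-degenerate for each $A_\chi$, which is a power of $A$ over $K^s$. Thus $eV(A_\chi)\ne0$ for every primitive idempotent $e$, since otherwise $e^tV(A_\chi^t)$ would be a non-zero part of the kernel. By Lemma \ref{l:idem}(2), the map $x\mapsto\bar x$ is injective on $\cS(A_\chi)$.

Suppose $r_C\geq2$. Take $\tilde K=K$ and $\Sigma=\{1,c\}$, and choose the $\chi_j$ as in Lemma \ref{l:choice}. A polarization of $A$ over $F$ identifies $(B_j^t)^c$ with $B_j$ up to isogeny, compatibly with the action of $E$. Choose $x_j$ and $y_j$ such that $x_j$ and $y_j^c$ are linearly independent in $\cS(B_j)$.

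The $\chi_j$-eigenspace of $N$ in $\VV$ is
$$V(B_j)\oplus V(B_j^t)^c\simeq V(B_j)^2 .$$
If $H$ did not contain it, absolute irreducibility would give a non-zero $E$-linear combination of the two projections which kills $H$. By Lemma \ref{l:choice} the same combination of $\bar x_j$ and $\bar y_j^c$ would vanish, contrary to our choice. The same argument applies to $x_j^c$ and $y_j$ in the $\chi_j^{-1}$-eigenspace. Therefore $H=\VV$, and \eqref{e:quad} gives $q=0$. This is a contradiction.
\end{proof}

\begin{remark}\label{r:unbounded}
Suppose that $v$ splits in $K$ and $W(A/K)=-1$. Let $\phi_-$ and $\phi_+$ be characters attached to the points $(1:-1)$ and $(1:1)$. The character $\phi_-\phi_+^{p^m}$ is not of anticyclotomic type, so its tower has growth number $0$. But it agrees with $\phi_-$ modulo $U^{p^m}$, and for large $m$ the two towers share infinitely many characters. By Lemma \ref{l:parity} the Selmer coranks in this tower are unbounded.
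\end{remark}

\end{document}
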